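\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{proof}{\par\noindent\textbf{Proof}\hspace{1em}}{\hfill$\Box$\bigskip}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\widehat{X}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Gr}{\mathrm{Gr}}

\begin{document}

\title{Scorza varieties in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zak bounded the dimension of the projective space spanned by a smooth variety of given dimension and positive secant defect. In characteristic zero he classified the extremal varieties, which he named Scorza varieties. We prove the full classification over an algebraically closed field of any characteristic, including $2$. The Scorza varieties are the quadric Veronese varieties, the Segre varieties $\PP^a\times\PP^b$ with $|a-b|\leq 1$, the line Grassmannians and the Cayley plane. No separability or reflexivity is assumed: Terracini's lemma is deduced from extremality and smoothness.
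\end{abstract}

\section{Introduction, Notation and Main Result}

\subsection{Secant defects and Scorza varieties}

In this paper we classify the Scorza varieties in positive characteristic. We begin with the definition and with earlier work. Some consequences, and an example of what can go wrong in characteristic $p$, are collected in the last section.

Let $\K$ be an algebraically closed field. Throughout, $X\subset\PP^N=\PP(V)$ is a smooth irreducible variety of dimension $n$ which spans $\PP^N$. If $SX$ is its secant variety, then the \emph{secant defect} of $X$ is $\delta=2n+1-\dim SX$. We always assume $\delta\geq1$, and we put
$$m(w)=\sum_{j\geq0}\max\{w-j\delta,0\}.$$
Zak \cite[Chapter V]{Zak} proved that $N+1\leq m(n+1)$. We call $X$ a \emph{Scorza variety} if $n\geq2\delta$ and $N+1=m(n+1)$. The Scorza varieties with $n=2\delta$ are the Severi varieties.

In characteristic zero, the Scorza varieties were classified by Zak \cite[Chapter VI]{Zak}. For $\delta$ dividing $n$, Chaput \cite{Cha} explained their relation with Jordan algebras, starting from Zak's description of the entry loci. Chiantini and Ciliberto \cite{CC} treated that case with smoothness replaced by a tangency condition, and Han \cite{Han} classified the varieties close to the bound for $\delta=1$. All of this work relies on Terracini's lemma and on the linearity of the general fibres of Gauss maps. Both can fail in positive characteristic.

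Less has been published in characteristic $p$. Dale \cite{Dale} studied Severi's theorem on the Veronese surface. Over arbitrary fields, Schillewaert and Van Maldeghem \cite{SVM,Imb} characterized the analogues of the Severi varieties, and more generally Segre varieties and line Grassmannians, by incidence axioms. These axioms postulate a nonsingular quadric through every two points, and it is pointed out in \cite{SVM} that the problem for secant defective varieties is not addressed there. Producing the quadrics is the first main task of the present paper.

\subsection{Varieties over the split composition algebras}\label{examples}

Let $f:T\to W$ be a quadratic map between vector spaces whose image spans $W$. We denote by $X(f)\subset\PP(\K\oplus T\oplus W)$ the closure of the set of points $(1,t,f(t))$, $t\in T$. We shall meet four kinds of maps, one for each split composition algebra.

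\begin{enumerate}
\item $T=\K^n$ and $f(t)=(t_it_j)_{i\leq j}$. Then $X(f)$ is the Veronese variety $v_2(\PP^n)$.
\item $T=\K^a\oplus\K^b$ and $f(u,u')=u\otimes u'$. Then $X(f)$ is the Segre variety $\PP^a\times\PP^b$.
\item $T=\K^r\oplus\K^r$ and $f(u,u')=u\wedge u'$. Then $X(f)$ is the Grassmannian $\Gr(2,r+2)$ in its Pl\"ucker embedding.
\item $T=\mathbb{O}\oplus\mathbb{O}$, with $\mathbb{O}$ the octonion algebra over $\K$ and $\nu$ its norm, and $f(s,s')=(\nu(s),ss',\nu(s'))$. Then $X(f)\subset\PP^{26}$ is the Cayley plane, the $16$-dimensional variety of type $\mathsf{E}_6$.
\end{enumerate}

These varieties are smooth, and two general points lie on a quadric of dimension $1$, $2$, $4$ and $8$, respectively, contained in the variety.

\subsection{Main Result}

\textbf{Main Result.} \emph{Let $\K$ be an algebraically closed field of any characteristic. Let $X\subset\PP^N$ be a smooth irreducible nondegenerate variety of dimension $n$ and secant defect $\delta\geq1$, with $n\geq2\delta$. Then $N+1\leq m(n+1)$, and equality holds if and only if $X$ is projectively equivalent to one of the following:}
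\begin{itemize}
\item \emph{$v_2(\PP^n)$ with $n\geq2$, and then $\delta=1$;}
\item \emph{$\PP^a\times\PP^b$ with $2\leq a\leq b\leq a+1$, and then $\delta=2$;}
\item \emph{$\Gr(2,r+2)$ with $r\geq4$, and then $\delta=4$;}
\item \emph{the Cayley plane, and then $\delta=8$.}
\end{itemize}

The inequality is Zak's, and we include a proof because we need a version of it for projections of $X$. Our contribution is the case of equality. We treat all $n$ together, whether or not $\delta$ divides $n$, and we do not use the classification in characteristic zero.

The proof has four parts. In Section~\ref{contact} we bound the loci along which a subspace can be tangent to $X$. In Section~\ref{quadrics} we prove Terracini's lemma for Scorza varieties and find a quadric through two general points. In Section~\ref{algebras} we show that these quadrics are smooth and determine the second fundamental form $\II$. In Section~\ref{graph} we show that $X=X(\II)$.

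\subsection{Notation}

We work with the affine cone $\X\subset V$, of dimension $n+1$. For $x\in\X\setminus\{0\}$, its tangent space is $T_x\subset V$. The closure of the set of sums of $j$ points of $\X$ is $\sigma_j$, so that $\dim\sigma_2=2n+2-\delta$. Linear spans are written $\<\cdot\>$. In every characteristic we have
\begin{equation}\label{easy}
T_x+T_y\subset T_{x+y}\sigma_2\qquad(x,y\in\X\setminus\{0\}).
\end{equation}

We use generic points in the sense of Weil. So all points have coordinates in a large algebraically closed extension of $\K$. Let $F$ be a field, or a list of points, subspaces and varieties, which then stands for their common field of definition over $\K$. We write $\loc(a/F)$ for the irreducible variety, defined over the algebraic closure of $F$, of which $a$ is a generic point. Its dimension $\dim(a/F)$ is a transcendence degree, and so
$$\dim(a,b/F)=\dim(a/F,b)+\dim(b/F).$$
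When no field is named, ``generic'' means generic over $\K$. A \emph{generic pair} is a generic point of $\X\times\X$, and similarly for triples. If an irreducible subvariety of $\X$, defined over any field, contains a generic point or pair of $\X$, then its own generic points or pairs are generic in $\X$ over $\K$.

\section{Contact cones}\label{contact}

In this section we make no assumption on $N$. For a closed cone $Y\subset\X$, let $T(Y)$ be the union of the spaces $T_y$, $y\in Y\setminus\{0\}$. As $X$ is smooth, $T(Y)$ is closed, and it is irreducible if $Y$ is. We call an irreducible cone $Y\neq\{0\}$ a \emph{contact cone} if $T(Y)$ lies in a hyperplane.

Our first lemma is a form of Zak's theorem on relative tangent and secant varieties \cite[Chapter I]{Zak}, which is usually derived from the connectedness theorem \cite{FH}; see also \cite{Sie}. We give a direct proof.

\begin{lemma}\label{finite}
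Let $Y\subset\X$ be an irreducible cone, $Y\neq\{0\}$.
\begin{itemize}
\item[$(1)$] The sum map $Y\times\X\to V$ is finite over $V\setminus T(Y)$.
\item[$(2)$] If $\dim Y>n+1-\delta$, then $Y+\X\subset T(Y)$. In particular $T(\X)=\sigma_2$.
\item[$(3)$] If $Y$ is a contact cone, then $\dim Y\leq n+1-\delta$ and $\dim T(Y)\geq\dim Y+n$.
\end{itemize}
\end{lemma}

\begin{proof}
The sum map is affine, so for (1) it suffices to check properness. Let $y(t)\in Y$ and $x(t)\in\X$ be Laurent series whose sum $z(t)$ is regular at $t=0$. Suppose that $y$ has a pole of order $a>0$. Then $y_0=t^ay$ and $y_0-t^az$ both lie in $\X$. For $f$ in the ideal of $\X$ we get
$$0=f(y_0)-f(y_0-t^az)=t^a\,df_{y_0}(z)+O(t^{2a}).$$
Hence $z(0)\in T_{y_0(0)}\subset T(Y)$, which proves (1).

In the situation of (2), the map $Y\times\X\to\sigma_2$ is not generically finite, so its image lies in $T(Y)$. Also $T(\X)\subset\sigma_2$, since tangent lines are limits of secants. This proves (2) and the first assertion of (3).

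Let $Y$ be a contact cone. By (1), the closure $S$ of $Y+\X$ has dimension $\dim Y+n+1$. Suppose that $T(Y)\cap S$ has codimension at least $2$ in $S$. Consider the minimal polynomial of a coordinate function of $Y\times\X$ over the function field of $S$. Its coefficients are regular in codimension $1$ on the normalization of $S$, hence everywhere on it. So the sum map is finite. This is absurd, as it contracts $\{(y,-y):y\in Y\}$.
\end{proof}

The next lemma enlarges a subvariety by $\delta$ dimensions. It is the mechanism behind Zak's superadditivity theorem, see \cite{Zak,Fan,HR}.

\begin{lemma}\label{sweep}
Let $y$ be a generic point of $\X$ and let $F$ be a field such that the cone over $A=\loc(y/F)$ is a contact cone. Let $x\in\X$ be generic over $F(y)$, and let $x'$ be a generic point of $\loc(y/x+y)$ over $F(x,y)$. Then $x+y-x'\in\X$, and $\loc(x'/F,x)$ contains $A$ and has dimension $\dim A+\delta$.
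\end{lemma}

\begin{proof}
Let $h\neq0$ be a linear form, algebraic over $F$, which vanishes on $T_a$ for all nonzero $a\in A$. The point $y'=x+y-x'$ is generic in $\loc(x/x+y)\subset\X$. This variety contains $x$, and $h(x)\neq0$, so $h(y')\neq0$. Therefore $h$ does not vanish at $x'-x=y-y'$. By Lemma~\ref{finite}(1), $y$ is algebraic over $F(x,x')$. Hence
$$\dim(x'/F,x)=\dim(y,x'/F,x)=\dim A+\delta.$$
Finally, $\loc(x'/F,x)$ contains $\loc(y/x+y)$, hence $y$, hence $A$.
\end{proof}

Now we consider linear projections. For a subspace $L\neq V$, let $Z_L$ be the closure of the image of $\X$ in $V/L$, and put $w(L)=\dim Z_L$. Suppose that $Z_L\neq V/L$, and let $x\in\X$ be generic over $L$, with image $\bar x$. We denote by $L^+\neq V$ the preimage in $V$ of $T_{\bar x}Z_L$, so that $\dim L^+=\dim L+w(L)$. This subspace contains $L+T_x$, and it is larger if the projection is inseparable. Since $L^+$ is defined over $(L,\bar x)$, the cone over $\loc(x/L,\bar x)$ is a contact cone.

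\begin{prop}\label{chain}
\begin{itemize}
\item[$(1)$] For every cone $C\subset V$ we have $\dim(L^++C)\leq\dim(L+\X+C)$.
\item[$(2)$] We have $w(L^+)\leq w(L)-\delta$.
\item[$(3)$] For every subspace $L\neq V$ we have $\codim L\leq m(w(L))$. In particular $N+1\leq m(n+1)$.
\end{itemize}
\end{prop}

\begin{proof}
Write $Z=Z_L$, and use bars for images in $V/L$. The set $T_{\bar x}Z+\bar C$ lies in the tangent cone at $\bar x$ to the closure of $Z+\bar C$. This gives (1).

Let $y\in\X$ be generic over $(L,x)$ and put $z=x+y$. Then $z\notin L^+$. By Lemma~\ref{finite}(1), $x$ is algebraic over $(L,\bar x,z)$. Hence
$$\dim(\bar x/L,\bar z)\geq\dim(\bar x/L,z)=\dim(x/L,z)=\delta,$$
and so $\dim(Z+Z)\leq2w(L)-\delta$. Now (2) follows from (1) with $C=\X$.

Assertion (3) is clear if $Z_L=V/L$. Otherwise it follows from (2) by induction on the codimension, because $m(w)=w+m(w-\delta)$.
\end{proof}

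We also need to sharpen Lemma~\ref{finite}(3) when the tangent subspace is not a hyperplane. This is what will allow us to treat the case where $\delta$ does not divide $n$.

\begin{prop}\label{refined}
Let $L$ be a subspace of codimension $c$, with $1\leq c\leq\delta$. Let $Y$ be an irreducible cone which contains a generic point of $\X$ and satisfies $T(Y)\subset L$. Then $\dim Y\leq n+2-\delta-c$.
\end{prop}

\begin{proof}
Let $F$ be a field of definition of $Y$ and $L$. Since $T(\X)=\sigma_2$, a generic point $e$ of $T(Y)$ over $F$ is generic in $\sigma_2$ over $\K$. So the pairs $(a,b)\in\X\times\X$ with $a-b=e$ form a variety of dimension $\delta$. By Lemma~\ref{finite}(3), the set $\{(a,b)\in(\X\setminus\{0\})^2:a-b\in L\}$ has a component $P$ whose codimension $\rho$ in $\X\times\X$ satisfies
$$\rho\leq(2n+2)-(\dim Y+n+\delta).$$
It remains to show that $\rho\geq c$. Suppose not, and let $(a,b)$ be generic in $P$ over $F$. The difference map $T_a\oplus T_b\to V/L$ kills the tangent space of $P$, so it has rank at most $\rho$. The linear forms vanishing on $L+T_a+T_b$ therefore form a space of dimension at least $c-\rho>0$. For a generic form $h$ in this space,
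$$\dim(a,b,h/F)\geq(2n+2-\rho)+(c-\rho).$$
On the other hand $\dim(h/F)\leq c$, while $\dim(a/F,h)$ and $\dim(b/F,h)$ are at most $n+1-\delta$ by Lemma~\ref{finite}(3). It follows that $\rho\geq\delta\geq c$, a contradiction.
\end{proof}

\section{The quadrics of a Scorza variety}\label{quadrics}

From now on, up to the end of the proof of the Main Result, $X$ is a Scorza variety. We write $n=k\delta+\varepsilon$ with $0\leq\varepsilon<\delta$, so that $k\geq2$. In this section we prove the following theorem.

\begin{theorem}\label{theoQ}
Let $(x,y)$ be a generic pair. Then $T_x+T_y=T_{x+y}\sigma_2$. Moreover, there is an irreducible quadric cone $Q_{xy}\subset\X$ of dimension $\delta+1$, defined over $\K(x,y)$ and spanning a subspace $\Pi_{xy}$ of dimension $\delta+2$, with the following properties.
\begin{itemize}
\item[$(1)$] It contains $\loc(x/x+y)$ and $\loc(y/x+y)$, and $T(Q_{xy})\subset T_x+T_y$.
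\item[$(2)$] Over $Q_{xy}$, the points $x,y$ are independent generic points of $Q_{xy}$.
\item[$(3)$] No nonzero singular point of $Q_{xy}$ is rational over a separable extension of $\K(x,y)$.
\end{itemize}
\end{theorem}

Separable extensions are not assumed to be algebraic here.

We first record what extremality says about Proposition~\ref{chain}. Choose independent generic points $x_1,\ldots,x_k$ of $\X$. Put $L_0=0$, and let $L_j=L_{j-1}^+$ be formed with the point $x_j$. The function $m$ is strictly increasing for $w\geq0$, and $m(w)>w$ for $w>\delta$. So we see inductively that $L_0,\ldots,L_k$ are well defined and that
\begin{equation}\label{equalities}
w(L_j)=n+1-j\delta,\qquad\codim L_j=m(n+1-j\delta),\qquad T_{x_1}+\cdots+T_{x_j}\subset L_j.
\end{equation}
In particular $\codim L_k=\varepsilon+1\leq\delta$. Applying Proposition~\ref{chain}(1) twice, we also obtain
\begin{equation}\label{sigma3}
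\dim\sigma_3\geq\dim(L_2+\X)=3n+3-3\delta>\dim\sigma_2.
\end{equation}

Our first aim is Terracini's lemma. We start with a way to recognize points of $\X$.

\begin{lemma}\label{maximal}
The cone $\X$ is an irreducible component of $\{p\in V:p+\X\subset\sigma_2\}$.
\end{lemma}

\begin{proof}
Suppose that a component $P$ contains $\X$ properly. Let $p,y,x$ be independent generic points of $P,\X,\X$. Then $z=p+y$ is generic in $\sigma_2$, and $A=\loc(y/z)$ has dimension at least $\delta+1$. As $p+\X\subset\sigma_2$, we have $T_y\subset T_z\sigma_2\neq V$. So the cone over $A$ is a contact cone. Lemma~\ref{sweep} gives $x'\in\X$ with $x+y-x'\in\X$ and $\dim(x'/z,x)\geq2\delta+1$.

The point $u=z+x$ is generic in $\sigma_3$, and $u-x'=p+(x+y-x')\in\sigma_2$. Hence the fibre of the sum map $\X\times\sigma_2\to\sigma_3$ over $u$ has dimension at least $2\delta+1$. But by (\ref{sigma3}) it has dimension at most $2\delta$.
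\end{proof}

Next we show that the fibres of two tangential projections have no curve in common through a generic point. Below, $v+T_x$ denotes the class of $v$ in $V/T_x$.

\begin{lemma}\label{transversal}
If $(x,y,v)$ is a generic triple, then $v$ is algebraic over $(x,y,v+T_x,v+T_y)$.
\end{lemma}

\begin{proof}
Suppose that $D=\loc(v/x,y,v+T_x,v+T_y)$ has dimension $d\geq1$. It lies in $G=\loc(v/x,v+T_x)$, which has dimension $\delta$ by (\ref{equalities}). Let $v'$ be generic in $D$ over $(x,y,v)$, and put $e=v'-v\in T_y$. We have
$$\dim(y,v,v'/x)=2n+2+d,\qquad\dim(v,v'/x)\leq n+1+\delta.$$
So the cone $R$ over $\loc(y/x,v,v')$ has dimension greater than $n+1-\delta$. By Lemma~\ref{finite}(2), $y+\X\subset T(R)$.

The vector $e$ lies in $T_r$ for all nonzero $r\in R$. Hence $T(R)$ is invariant under translation by $\<e\>$, and $y+\<e\>+\X\subset T(R)\subset\sigma_2$. Since $y$ is generic in $\X$, Lemma~\ref{maximal} shows that the line $y+\<e\>$ lies in $\X$. Therefore $\<y,v'-v\>\subset\X$, and by closure this holds for all $v'\in D$.

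Now let $v'$ tend to a point at infinity $\<e_0\>$ of the affine variety $D$. We obtain $\<y,e_0\>\subset\X$, and so $y\in T_{e_0}$. But $e_0$ lies in the cone over $G$, which is a contact cone algebraic over $(x,v)$. Hence $y$ lies in a hyperplane algebraic over $(x,v)$. This is impossible, as $y$ is generic over $(x,v)$.
\end{proof}

\begin{lemma}\label{terracini}
For a generic pair $(x,y)$ we have $T_x+T_y=T_{x+y}\sigma_2$. Consequently $\K(x,y)$ is separable over $\K(x+y)$.
\end{lemma}

\begin{proof}
Choose successively $v\in\X$, $v'\in\loc(v/x,v+T_x)$ and $v''\in\loc(v'/y,v'+T_y)$, each generic over all previous points. Both $(x,y,v')$ and $(x,y,v'')$ are generic triples, and $\dim(v',v''/x,y,v)=2\delta$. We have $v'+T_x=v+T_x$ and $v'+T_y=v''+T_y$. So $v'$ is algebraic over $(x,y,v,v'')$ by Lemma~\ref{transversal}, and $\dim(v''/x,y,v)=2\delta$.

Put $L=T_x+T_y$. Since $v''-v\in L$, it follows that $w(L)\leq n+1-2\delta$. By Proposition~\ref{chain}(3),
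$$\dim L\geq m(n+1)-m(n+1-2\delta)=\dim\sigma_2.$$
Together with (\ref{easy}), this proves the lemma.
\end{proof}

Gauss fibres need not be linear, so Terracini's lemma alone does not yield the quadrics. We use the following bound instead.

\begin{lemma}\label{gamma}
Every irreducible cone $Y\subset\X$ with $x_1\in Y$ and $T(Y)\subset T_{x_1}+T_{x_2}$ has dimension at most $\delta+1$. If equality holds, then $Y$ lies in an irreducible cone $\Gamma$ of dimension $(k-1)\delta+1$ which is maximal subject to $T(\Gamma)\subset L_k$.
\end{lemma}

\begin{proof}
After enlarging $Y$ to a maximal such cone, we may assume that it is algebraic over $(x_1,x_2)$. Put $\Gamma_2=Y$. Suppose that $2\leq j<k$, and that $\Gamma_j\supset Y$ is an irreducible cone, algebraic over $(x_1,\ldots,x_j)$, with $T(\Gamma_j)\subset T_{x_1}+\cdots+T_{x_j}$. Apply Lemma~\ref{sweep} with $A=\Gamma_j$ and $x=x_{j+1}$. By (\ref{easy}) and Lemma~\ref{terracini}, the resulting point $x'$ satisfies $T_{x'}\subset T_x+T_y$. So the cone $\Gamma_{j+1}$ over $\loc(x'/x_1,\ldots,x_{j+1})$ has the corresponding properties, and $\dim\Gamma_{j+1}\geq\dim\Gamma_j+\delta$.

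We end with $\Gamma=\Gamma_k$. Proposition~\ref{refined}, applied to $L_k$, gives
$$\dim Y+(k-2)\delta\leq\dim\Gamma\leq n+1-\delta-\varepsilon=(k-1)\delta+1.$$
The same upper bound applies to every irreducible cone containing $\Gamma$ whose tangent spaces lie in $L_k$. Both assertions follow.
\end{proof}

We can now construct the quadrics. Let $(x,y)$ be a generic pair, and put $z=x+y$ and $L=T_x+T_y$. Let $A$ and $A'$ be the cones over $\loc(x/z)$ and $\loc(y/z)$, respectively.

\begin{lemma}\label{planar}
The union $Q=A\cup A'$ is a quadric in a subspace $\Pi$ of dimension $\delta+2$.
\end{lemma}

\begin{proof}
The variety $\loc(x/z)$ has dimension $\delta$. It is not a cone, for otherwise $y+\<x\>\subset\X$ and $X$ would be linear. So $A$ and $A'$ have dimension $\delta+1$. By (\ref{easy}) and Lemma~\ref{gamma}, they are components of the closure of $\{v:T_v\subset L\}$. In particular they are algebraic over $L$.

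Let $(a,a')$ be generic in $A\times A'$ over $L$. This is a generic pair of $\X$, so $L=T_a+T_{a'}=T_{a+a'}\sigma_2$. Thus $L$ is determined by $a+a'$, and $\dim(a/L,a+a')=\delta$. Hence the closure $\Pi$ of $A+A'$ has dimension $\delta+2$.

We continue with a standard argument on joins, cf.~\cite{Adl}. The cone $A$ is not invariant under translation by $\<a'\>$, since $\Pi\neq A$. So $\Pi$ is the closure of $A+\<a'\>$, and it is invariant under $\<a'\>$, hence under $\<A'\>$. Likewise it is invariant under $\<A\>$. Therefore $\Pi=\<A,A'\>$, and $Q$ is a reduced hypersurface of $\Pi$ of degree at least $2$.

The line joining $a$ and $a'$ is a generic line of $\PP(\Pi)$, so it contains $\deg Q$ distinct points of $X$. But a generic secant of $X$ is not a trisecant. Indeed, $N-n\geq2$, so a general curve section of $X$ is smooth and not planar. After an isomorphic projection to $\PP^3$, the claim is the trisecant lemma for smooth nonplanar curves, which holds in every characteristic \cite[IV.3.8 and IV.3.9]{Har}. Hence $\deg Q=2$.
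\end{proof}

Since $\K(x,y)$ is separable over $\K(z)$, the varieties $A$, $A'$ and $\Pi$ are defined over $\K(x,y)$. In characteristic zero, $Q$ would now be smooth by \cite{FR}. The next lemma is the part of that statement which we can prove at once.

\begin{lemma}\label{vertex}
No nonzero singular point of $Q$ is rational over a separable extension of $\K(x,y)$.
\end{lemma}

\begin{proof}
Let $v$ be such a point, rational over $F$. Let $q$ be an equation of $Q$ in $\Pi$, with polar form $b$. As $v$ is singular on $Q$, we have $z\in\Pi\subset T_v$. So $df_v(z)=0$ for every $f$ in the ideal of $\X$ over $\K$. Every derivation $\partial$ of $\K(z)$ over $\K$ extends to $F$. It satisfies $\partial v\in T_v$ and
$$df_v(\partial z)+H_{f,v}(\partial v,z)=0,$$
where $H_{f,v}$ is the Hessian of $f$ at $v$. The vectors $\partial z$ span $T_z\sigma_2$. Hence $\dim\sigma_2\leq n+1+\rho$, where $\rho$ is the rank of the linear map $u\mapsto(H_{f,v}(u,z))_f$ on $T_v$.

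Each $f|_\Pi$ is divisible by $q$, so $H_{f,v}|_\Pi$ is a scalar multiple of $b$. The kernel of our map therefore contains $\{u\in\Pi:b(u,z)=0\}$, which has dimension at least $\delta+1$. So $\rho\leq n-\delta$ and $\dim\sigma_2\leq2n+1-\delta$, a contradiction.
\end{proof}

If $A\neq A'$, then these are hyperplanes of $\Pi$, and $A\cap A'$ contradicts Lemma~\ref{vertex}. So $Q_{xy}=Q$ is irreducible. The pair $(a,a')$ in the proof of Lemma~\ref{planar} has $Q_{aa'}=Q$ and so satisfies assertion~(2). As all generic pairs are conjugate over $\K$, Theorem~\ref{theoQ} is proved.

We fix coordinates on these quadrics. The points $x,y$ are not orthogonal, since $Q_{xy}$ does not lie in its tangent hyperplane at $x$. The orthogonal complement of $\<x,y\>$ in $\Pi_{xy}$ lies in $E_{xy}=T_x\cap T_y$, and both spaces have dimension $\delta$. So there is a quadratic form $q_{xy}\neq0$ on $E_{xy}$ such that
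\begin{equation}\label{normalform}
Q_{xy}=\{\alpha x+s+\beta y:\ s\in E_{xy},\ q_{xy}(s)=\alpha\beta\}.
\end{equation}

We end this section with a consequence of Theorem~\ref{theoQ}(3).

\begin{cor}\label{injective}
If $Z_L\neq V/L$ and the pair $(x,y)$ is generic over $L$, then $L\cap\Pi_{xy}=0$.
\end{cor}

\begin{proof}
The intersection is defined over a separable extension of $\K(x,y)$. If it is nonzero, then it contains a vector $p\neq0$ which is not a singular point of $Q_{xy}$. So $Q_{xy}+\<p\>$ is dense in $\Pi_{xy}$, and the image of $\Pi_{xy}$ lies in $Z_L$. Hence $Z_L$ is closed under addition. Since it spans $V/L$, this is a contradiction.
\end{proof}

\section{The second fundamental form}\label{algebras}

Fix a generic point $x$. Put $T=T_x/\<x\>$ and $W=V/T_x$, and use bars for images in $W$. Near $x$, the variety $X$ is formally a graph over its tangent space. The quadratic part of this graph is the second fundamental form $\II:T\to W$. We denote its polarization by $B(t,t')=\II(t+t')-\II(t)-\II(t')$. In characteristic $2$, the map $\II$ is not determined by $B$.

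\begin{theorem}\label{theoII}
We have $\delta\in\{1,2,4,8\}$. Accordingly, $\II$ is linearly equivalent to the first, second, third or fourth map of Subsection~\ref{examples}, with $|a-b|\leq1$ in the second case.
\end{theorem}

For $y$ generic over $x$, let $S_y\subset T$ be the image of $E_{xy}$. It is the tangent space to the projective quadric at $x$. It carries the form $q_y=q_{xy}$, with polar form $b_y$. By (\ref{normalform}),
\begin{equation}\label{onS}
\II(s)=q_y(s)\,\bar y\qquad(s\in S_y).
\end{equation}

\begin{lemma}\label{cover}
A generic vector of $S_y$ over $(x,y)$ is generic in $T$ over $x$. Moreover, $\II(T)$ spans $W$.
\end{lemma}

\begin{proof}
Write $Q=Q_{xy}$, and let $e$ be generic in $T_xQ$. Then $\dim(x,e/Q)=2\delta+2$. The tangent hyperplanes of $Q$ cover a dense subset of $\Pi_{xy}$, so $e$ is generic in $\Pi_{xy}$ over $Q$. It follows that $\dim(x/e,Q)=\delta$, and that $e$ is generic in $\sigma_2$ over $\K$. Hence $\dim(x,e)\geq\dim\sigma_2+\delta=2n+2$, which is the first assertion. The second follows from (\ref{onS}).
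\end{proof}

The next lemma is the source of the composition algebras. In characteristic zero, Clifford structures on the second fundamental form of a defective variety were exploited by Landsberg \cite{Lan}; see also Russo \cite{Rus}.

Let $(x,y,y')$ be a generic triple. By Corollary~\ref{injective}, we may identify $\Pi_{yy'}$ with its image in $W$.

\begin{lemma}\label{composition}
We have $S_y\cap S_{y'}=0$ and $B(S_y,S_{y'})\subset E_{yy'}$. For $s\in S_y$ and $s'\in S_{y'}$,
\begin{equation}\label{comp}
q_{yy'}(B(s,s'))=q_y(s)\,q_{y'}(s').
\end{equation}
\end{lemma}

\begin{proof}
We have $E_{xy}\cap E_{xy'}=T_x\cap E_{yy'}=0$, and $x$ does not lie in $L=T_y+T_{y'}$. Hence $S_y\cap S_{y'}=0$.

Since $\codim L=m(n+1-2\delta)$, Proposition~\ref{chain}(3) gives $w(L)\geq n+1-2\delta$. As $x$ is generic over $L$, the reduced variety $\X\cap\<L,x\>$ has a unique component $\Phi$ through $x$. It is smooth at $x$ and has dimension at most $2\delta+1$.

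Let $y''$ be $y$, $y'$, or a generic point of $Q_{yy'}$. Then $Q_{xy''}\subset\<x,T_{y''}\>\subset\<L,x\>$, so $Q_{xy''}\subset\Phi$. Consequently $T_x\Phi/\<x\>=S_y\oplus S_{y'}$, and this space contains $S_{y''}$. For generic $y''$, a generic vector of $S_{y''}$ determines $\<y''\>$ by (\ref{onS}). It therefore has dimension $2\delta$ over $(x,y,y')$, and so it is generic in $S_y\oplus S_{y'}$. Thus
$$\II(s+s')=q_y(s)\,\bar y+B(s,s')+q_{y'}(s')\,\bar y'\in Q_{yy'}$$
for all $s,s'$. Write $B(s,s')=\alpha\bar y+\gamma+\beta\bar y'$ with $\gamma\in E_{yy'}$. By (\ref{normalform}),
$$q_{yy'}(\gamma)=(q_y(s)+\alpha)(q_{y'}(s')+\beta).$$
The terms of bidegree $(3,1)$ and $(1,3)$ in $(s,s')$ show that $\beta=\alpha=0$. What remains is (\ref{comp}).
\end{proof}

\begin{lemma}\label{bijective}
Let $s\in S_y$ be rational over a separable extension $F$ of $\K(x,y)$, with $q_y(s)\neq0$. For $y'$ generic over $F$, the map $B(s,\cdot):S_{y'}\to E_{yy'}$ is bijective. Moreover, $B(s,\cdot)$ induces a bijection $B_s:T/S_y\to\bar T_y/\<\bar y\>$.
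\end{lemma}

\begin{proof}
By (\ref{comp}) and its polarization in $s'$, the kernel of the first map consists of singular points of $Q_{xy'}$. It is defined over $F(y')$, which is separable over $\K(x,y')$. So it is zero by Theorem~\ref{theoQ}(3).

By Lemma~\ref{cover}, the spaces $S_{y'}$ cover a dense subset of $T$. So $B(s,T)\subset\bar T_y$, and $B_s$ is well defined. By the same lemma at the point $y$, the spaces $E_{yy'}$ cover a dense subset of $T_y/\<y\>$. So $B_s$ is surjective. Its source and target both have dimension $n-\delta$.
\end{proof}

The map $B_s$ is defined for all $s\in S_y$ by linearity. Fix $e\in S_y$, rational over $\K(x,y)$, with $q_y(e)\neq0$. For $s\in S_y$ we consider the operator
$$c(s)=B_e^{-1}B_s$$
on $T/S_y$. For $y'$ generic over $(x,y)$, we regard $S_{y'}$ as a subspace of $T/S_y$. It is invariant under all operators $c(s)$.

We now settle the smoothness of the quadrics. Only characteristic $2$ needs further work.

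\begin{lemma}\label{smooth}
If $\delta\geq2$, then $b_y$ is nondegenerate. For every $\delta$, the projective quadric defined by $Q_{xy}$ is smooth.
\end{lemma}

\begin{proof}
An irreducible conic is smooth, so we assume $\delta\geq2$. Suppose that the radical of $b_y$ contains a vector $r\neq0$. We may take $r$ rational over $\K(x,y)$. By Theorem~\ref{theoQ}(3) we have $q_y(r)\neq0$, and so the characteristic is $2$.

Let $y'$ be generic, and let $s'$ be generic in $S_{y'}$. Polarizing (\ref{comp}) in $s$, we see that $B(r,s')$ is orthogonal to $B(S_y,s')$. The latter space is $E_{yy'}$, by Lemma~\ref{bijective} with $y$ and $y'$ interchanged. By the same lemma, $B(r,s')$ is generic in $E_{yy'}$. So the polar form of $q_{yy'}$ vanishes. As all generic pairs are conjugate, $b_y=0$. Theorem~\ref{theoQ}(3) now says that $q_y(s)\neq0$ for every nonzero $s\in S_y$ which is rational over a separable extension of $\K(x,y)$. For all such $s$, the operator $c(s)$ is invertible.

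We claim that $\delta$ divides $n$. Choose independent generic points $y_1,y_2,\ldots$ over $(x,y)$, and let $U_j$ be the sum of $S_{y_1},\ldots,S_{y_j}$ in $T/S_y$. Suppose that $U_j\neq T/S_y$. Then $S_{y_{j+1}}\not\subset U_j$ by Lemma~\ref{cover}. If these two spaces meet nontrivially, then their intersection contains a vector $t\neq0$ which is rational over $F=\K(x,y,y_1,\ldots,y_{j+1})$. The map $S_y\to S_{y_{j+1}}$, $s\mapsto c(s)t$, is defined over $F$ and injective on $F$-rational vectors, so it is bijective. Since $U_j$ is invariant, this gives $S_{y_{j+1}}\subset U_j$, a contradiction. Hence $\dim U_{j+1}=\dim U_j+\delta$, and the claim follows.

So $L=L_{k-1}$ has codimension $\delta+2$, and $w(L)=\delta+1$. Let $(u,v)$ be a pair which is generic over $L$. By Corollary~\ref{injective}, the projection identifies $\Pi_{uv}$ with $V/L$, and hence $Q_{uv}$ with $Z_L$. It therefore defines a retraction of $\X$ onto $Q_{uv}$. Since $\X$ is smooth away from $0$, so is $Q_{uv}$. But $q_{uv}$ has zero polar form, so it is the square of a linear form, whose kernel consists of singular points. This contradicts $\delta\geq2$.
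\end{proof}

If $\delta=1$, then $\dim W=m(n)=n(n+1)/2$. As $\II(T)$ spans $W$, Theorem~\ref{theoII} follows in this case.

Suppose now that $\delta\geq2$. Then (\ref{comp}) is a composition of three quadratic forms of the same dimension with nondegenerate polar forms. We apply the theorem of Hurwitz, in the form valid in all characteristics (see \cite[\S33]{KMRT} or \cite[Chapter 1]{SV}). It says that $\delta\in\{2,4,8\}$, and that $S_y$, $S_{y'}$ and $E_{yy'}$ can be identified with the split composition algebra of dimension $\delta$. Under this identification $B$ becomes the product, the three forms become multiples of the norm, and we may take $e=1$.

\begin{lemma}\label{octonions}
If $\delta=8$, then $n=16$.
\end{lemma}

\begin{proof}
The operators $c(s)$ act on $S_{y'}$ as the left multiplications of the octonion algebra. This action is irreducible. Indeed, the left multiplications by a nondegenerate $6$-dimensional space of elements of trace zero generate its Clifford algebra, which is an algebra of $8\times8$ matrices.

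So $T/S_y$ is a sum of simple modules of dimension $8$ over the algebra generated by the $c(s)$. Suppose that it is not simple. Then, by the density theorem, a generic vector generates a submodule of dimension at least $16$. But a generic vector lies in some $S_{y'}$. Hence $n-8=8$.
\end{proof}

Thus for $\delta=8$ we have $T=S_y\oplus S_{y'}$, and Lemma~\ref{composition} shows that $\II$ is the fourth map of Subsection~\ref{examples}.

We are left with $\delta\in\{2,4\}$. Let $\Lambda$ be the set of minimal left ideals of the algebra $S_y$. For $\delta=2$ it consists of the two isotropic lines. For $\delta=4$ it is one of the two families of totally isotropic planes, namely the spaces of $2\times2$ matrices which kill a given line. This set does not depend on $y'$, since all choices of $y'$ are conjugate over the algebraic closure of $\K(x,y)$. For $\lambda\in\Lambda$ we put
$$U_\lambda=\{t\in T:B(\lambda,t)=0\}.$$
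Let $\lambda,\mu\in\Lambda$ be distinct. Then $\lambda+\mu=S_y$, so Lemmas~\ref{bijective} and~\ref{smooth} give $U_\lambda\cap U_\mu=0$. The space $S_{y'}\cap U_\lambda$ is the right annihilator of $\lambda$. In both algebras this annihilator is totally isotropic, and
\begin{equation}\label{split}
S_{y'}=(S_{y'}\cap U_\lambda)\oplus(S_{y'}\cap U_\mu).
\end{equation}

We state the last step for subspaces of $T$, as we shall use it again.

\begin{lemma}\label{hermitian}
Let $\delta\in\{2,4\}$. Let $T'\subset T$ be a subspace and $f$ a quadratic map on $T'$, both defined over an algebraically closed field $F\supset\K(x,y)$. Suppose that, for some $y'$ generic over $(x,y)$, the space $S_{y'}$ lies in $T'$ and contains a generic vector of $T'$ over $F$. Suppose also that $f$ vanishes on the isotropic vectors of $S_{y'}$.

Then $T'=(T'\cap U_\lambda)\oplus(T'\cap U_\mu)$ for distinct $\lambda,\mu\in\Lambda$ defined over $F$. Moreover, $f$ is a linear image of the second (if $\delta=2$) or third (if $\delta=4$) map of Subsection~\ref{examples}, and $\dim\<f(T')\>\leq m(\dim T'+1-\delta)$.
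\end{lemma}

\begin{proof}
Write $U'_\lambda=T'\cap U_\lambda$. By (\ref{split}), a generic vector of $T'$ lies in $U'_\lambda\oplus U'_\mu$, which is the first assertion. Its two components are generic in $U'_\lambda$ and $U'_\mu$, and they are isotropic vectors of $S_{y'}$. So $f$ vanishes on both summands, and $f(u+u')$ is bilinear in $(u,u')\in U'_\lambda\times U'_\mu$.

For $\delta=2$ the image therefore spans at most $\lfloor(\dim T')^2/4\rfloor=m(\dim T'-1)$ dimensions.

For $\delta=4$, choose a third element $\kappa\in\Lambda$. Then $U'_\kappa$ is the graph of an isomorphism $U'_\lambda\to U'_\mu$, by which we identify these spaces. As $f$ vanishes on $U'_\kappa$, the bilinear map is alternating. If $\dim T'=2r$, its image spans at most $r(r-1)/2=m(2r-3)$ dimensions.
\end{proof}

We apply this with $T'=T$ and $f=\II$. The image spans $W$, which has dimension $m(n+1-\delta)$. So the linear map in the lemma is an isomorphism, and $|a-b|\leq1$ if $\delta=2$. This completes the proof of Theorem~\ref{theoII}. In particular,
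\begin{equation}\label{eps}
\mbox{either }\varepsilon=0,\quad\mbox{or }\delta\in\{2,4\}\mbox{ and }\varepsilon=\delta/2.
\end{equation}

\section{A Scorza variety is the graph of its second fundamental form}\label{graph}

It remains to recover $X$ from $\II$. To do so, we find a hyperplane which is tangent to $X$ along a subvariety of the largest possible dimension, and we use the span of this subvariety as a complement to $T_x$.

Call an irreducible cone $Y\subset\X$ a \emph{flat} if independent generic points $a,b$ of $Y$ form a generic pair of $\X$ and satisfy $Q_{ab}\subset Y$. The cone $\Gamma$ which Lemma~\ref{gamma} associates with $Q_{x_1x_2}$ is a flat. Indeed, it contains $x_1$ and $x_2$. It is a component of the closure of $\{v:T_v\subset L_k\}$, and this set contains the irreducible variety $Q_{ab}$ through the generic point $a$ of $\Gamma$.

In the next lemma we use the notation of Section~\ref{algebras} at the point $a$.

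\begin{lemma}\label{flat}
Let $a,b$ be independent generic points of a flat $Y$. Then a generic vector $t$ of $S_b$ is generic in $T_aY/\<a\>$ over $(Y,a)$.
\end{lemma}

\begin{proof}
By (\ref{equalities}), $Q_{ab}$ is a component of $\X\cap\<T_a,b\>$. So by (\ref{onS}) it is algebraic over $(a,t)$. Since $\dim(Q_{ab}/Y,a)\geq\dim Y-\delta-1$, we get $\dim(t/Y,a)\geq\dim Y-1$.
\end{proof}

So for $\delta\in\{2,4\}$, Lemma~\ref{hermitian} applies to $T'=T_aY/\<a\>$ and $y'=b$, provided that the auxiliary point $y$ is chosen generic over $(Y,a,b)$.

\begin{prop}\label{hyperplane}
There are a linear form $h\neq0$ vanishing on $L_k$ and an irreducible cone $Y\subset\X$ of dimension $n+1-\delta$ such that $h$ vanishes on $T(Y)$.
\end{prop}

\begin{proof}
If $\varepsilon=0$, then $L_k$ is a hyperplane and we take $Y=\Gamma$. By (\ref{eps}), we may now assume that $\delta\in\{2,4\}$ and $\varepsilon=\delta/2$.

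Let $a$ be generic in $\Gamma$, and put $T=T_a/\<a\>$ and $T'=T_a\Gamma/\<a\>$. By Lemma~\ref{hermitian}, the images of two distinct spaces $U_\lambda$ are complementary in $T/T'$, which has dimension $3\delta/2$. If $\delta=2$, then one of these images has dimension at least $2$. If $\delta=4$, then there are infinitely many of them, all of dimension $3$. In both cases, the closure of their union has dimension at least $\delta$.

A generic vector of $U_\lambda$ is an isotropic vector of some $S_b$, so it is the direction of a line through $a$ in $Q_{ab}$. By closure, every vector of $U_\lambda$ is the direction of a line through $a$ in $\X\cap T_a$, and hence in $D=\X\cap L_k$. So the normal cone of $\Gamma$ in $D$ has a fibre of dimension at least $\delta$ at the generic point $a$. Therefore $D$ has a component $D'$ with
$$\dim D'\geq\dim\Gamma+\delta=n+1-\varepsilon.$$

Let $p$ be generic in $D'$ over $L_k$. Since $T_pD'\subset L_k$, the image of $T_p$ in $V/L_k$ has dimension at most $\varepsilon$. Hence some form $h\neq0$ vanishes on $L_k+T_p$. The line $\<h\>$ belongs to a projective space of dimension $\varepsilon$ defined over $L_k$, so
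$$\dim(p/L_k,\<h\>)\geq n+1-2\varepsilon=n+1-\delta.$$
We let $Y$ be the cone over $\loc(p/L_k,\<h\>)$. By Lemma~\ref{finite}(3), its dimension is exactly $n+1-\delta$.
\end{proof}

We keep $h$ and $Y$ fixed from now on.

\begin{lemma}\label{meets}
For every generic pair $(u,v)$, the quadric $Q_{uv}$ meets $Y\setminus\{0\}$. Moreover, $Y$ is a flat.
\end{lemma}

\begin{proof}
Let $(y,x)$ be generic in $Y\times\X$ over $Y$. By Lemma~\ref{finite}(1), the point $z=y+x$ has dimension $2n+2-\delta$ over $Y$, so it is generic in $\sigma_2$. The pair $(y,x)$ lies on a component of the fibre of $\X\times\X\to\sigma_2$ over $z$. A generic point $(u,v)$ of this component is a pair which is generic over $Y$. By Theorem~\ref{theoQ}(1), we have $y\in Q_{uv}$. Meeting $\PP(Y)$ is a closed condition on projective quadrics, so the first assertion follows for all pairs which are generic over $\K$.

We claim that $Y$ contains every point $v$, generic over $\K$, for which $h(T_v)=0$. Choose $u$ generic over $(Y,h,v)$, and let $y\neq0$ lie in $Q_{uv}\cap Y$. The kernel of $h$ on $\Pi_{uv}$ is the tangent hyperplane to $Q_{uv}$ at both $v$ and $y$. A smooth quadric has distinct tangent hyperplanes at distinct points, in every characteristic. So $\<v\>=\<y\>$, and the claim follows.

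In particular $x_1,x_2\in Y$. Hence independent generic points $a,b$ of $Y$ form a generic pair. As $h$ vanishes on $T(Q_{ab})\subset T_a+T_b$, the claim also shows that $Q_{ab}\subset Y$.
\end{proof}

\begin{lemma}\label{span}
We have $\dim\<Y\>\leq m(n+1-\delta)$.
\end{lemma}

\begin{proof}
Let $a,b$ be independent generic points of $Y$. If $\delta=8$, then $Y=Q_{ab}$ and the assertion is clear.

Otherwise, let $f$ be the second fundamental form of $Y$ at $a$. It is a quadratic map from $T'=T_aY/\<a\>$, of dimension $n-\delta$, to $V/T_aY$. As $Q_{ab}\subset Y$, we have $f(s)\equiv q_b(s)\,b$ modulo $T_aY$ for $s\in S_b$. So $f(T')$ spans $\<Y\>/T_aY$. This span has dimension at most $m(n+1-2\delta)$. For $\delta=1$ that is the number of quadratic monomials on $T'$, and for $\delta\in\{2,4\}$ it is the bound of Lemma~\ref{hermitian}. Adding $\dim T_aY=n+1-\delta$ gives the result.
\end{proof}

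We can now finish the proof of the Main Result.

\begin{prop}\label{final}
The variety $X$ is projectively equivalent to $X(\II)$.
\end{prop}

\begin{proof}
Take a pair which is generic over $(Y,h)$, and rescale it to a pair $(x,v)$ with $h(x)=h(v)=1$. Its quadric $Q$ meets $Y$ in a point $y\neq0$, and $\ker h$ cuts out the tangent hyperplane to $Q$ at $y$. So $x$ and $y$ are not orthogonal, and the orthogonal complement of $\<x,y\>$ in $\<Q\>$ lies in $T_x\cap\ker h$. We identify the latter space with $T$. The equation of $Q$ then gives
$$v=x+s+\beta y,\qquad s\in T,\qquad\beta\bar y=\II(s).$$
In particular, the image of $\<Y\>$ in $W$ contains $\bar v$. As $v$ is generic over $(Y,x)$, this image is all of $W$. By Lemma~\ref{span}, the map $\<Y\>\to W$ is an isomorphism, and so
$$V=\<x\>\oplus T\oplus\<Y\>.$$
This decomposition does not depend on $v$, and in it $v=(1,s,\II(s))$. Hence $X\subset X(\II)$, and both varieties are irreducible of dimension $n$.
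\end{proof}

By Theorem~\ref{theoII}, $X$ is projectively equivalent to one of the listed varieties over an extension of $\K$. By the Nullstellensatz, the same holds over $\K$.

Conversely, take a variety in the list, and let $\delta_0\in\{1,2,4,8\}$ be the stated value. The quadrics through two general points show that $\delta\geq\delta_0$. The dimension counts of Section~\ref{algebras} show that $N+1$ equals $m(n+1)$ computed with $\delta_0$. A larger value of $\delta$ would make $m(n+1)$ smaller, contrary to Proposition~\ref{chain}(3). So $\delta=\delta_0$, and the Main Result is proved.

\section{Further consequences and remarks}

Two statements which are known in characteristic zero from \cite{Zak} now hold in every characteristic. In the following corollary, $X$ is again any smooth irreducible nondegenerate variety with $\delta\geq1$.

\begin{cor}
\begin{itemize}
\item[$(1)$] If $n\geq2$, then $N\leq n(n+3)/2$, with equality only for $v_2(\PP^n)$.
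\item[$(2)$] Let $k\geq2$ and suppose that $\sigma_k\neq V$. Then $n\geq k\delta$. Equality holds only for $v_2(\PP^k)$, $\PP^k\times\PP^k$, $\Gr(2,2k+2)$ and, if $k=2$, the Cayley plane.
\end{itemize}
\end{cor}

\begin{proof}
The number $m(n+1)$ equals $(n+1)(n+2)/2$ for $\delta=1$ and is smaller for $\delta>1$. This gives (1).

For (2), Proposition~\ref{chain}(1) gives $\dim(L_j+\X)\leq\dim\sigma_{j+1}<\dim V$ for $j<k$. So the chain $L_0,\ldots,L_k$ can be formed, and $1\leq w(L_k)\leq n+1-k\delta$. If $n=k\delta$, then $w(L_j)=n+1-j\delta$ for all $j\leq k$. Hence $\dim V\geq m(n+1)$, and the Main Result applies.
\end{proof}

Finally, we show that the failure of Terracini's lemma is a real obstacle in this problem. Let $\K$ have characteristic $p>0$. For a column vector $c$, let $c^{(p)}$ be obtained by raising each entry to the $p$-th power. The map $(c_0,c_1,c_2)\mapsto(c_0,c_1^{(p)},c_2^{(p)})$ is an additive bijection of the space of $3\times3$ matrices. It takes the matrices of rank at most $1$ onto the cone
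$$\{(\lambda_0c,\ \lambda_1c^{(p)},\ \lambda_2c^{(p)}):\ c\in\K^3,\ \lambda_0,\lambda_1,\lambda_2\in\K\}.$$
By additivity, all secant varieties of this cone have the same dimensions as those of $\PP^2\times\PP^2$. Yet its general tangent space contains all matrices of the form $(c,0,0)$. So two general tangent spaces meet in dimension at least $3$, although $\delta=2$. By Theorem~\ref{theoQ}, the corresponding projective variety is singular. The same construction works for larger matrices.

So the dimensions of the secant varieties do not by themselves imply Terracini's lemma, and smoothness has to be used away from the general point. In our proof this happens in Lemma~\ref{finite}, which concerns the points at infinity of the fibres of the sum map, and again at the vertices of the quadrics in Lemmas~\ref{vertex} and~\ref{smooth}.

Chiantini and Ciliberto \cite[Section 3]{CC} observe that Zak's classification appears to rely on the smoothness of the general higher entry loci, which can fail for other smooth varieties. The proof given here makes no use of that property, in any characteristic.

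\end{document}
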